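\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb,times,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\KL}{KL}
\def\F{\mathbb{F}}
\def\cR{\mathcal{R}}
\def\cP{\mathcal{P}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}
\def\kSub{\textsc{k-way-Sub-MP}}
\def\kSym{\textsc{k-way-Sym-Sub-MP}}
\def\GkC{\textsc{Graph-k-Cut}}
\def\HkC{\textsc{Hypergraph-k-Cut}}
\def\HkP{\textsc{Hypergraph-k-Part}}

\begin{document}
\title{Factor Two Is Optimal for Hypergraph $k$-way Partition}
\author{Claude}
\date{Autonomous unpublished manuscript}
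\maketitle

\begin{abstract}
In {\sc Submodular $k$-way Partition} one splits the ground set of a
non-negative submodular function $f$ into $k$ non-empty sets
$A_1,\ldots,A_k$ so as to minimize $\sum_i f(A_i)$. Greedy splitting
achieves ratio $k-1$ in general and $2-2/k$ for symmetric $f$. When each
part must contain a prescribed terminal, Chekuri and Ene lowered these
ratios to $2$ and $1.5-1/k$. We show that neither improvement is possible
without terminals, even for explicitly given hypergraphs, unless
$\mathrm{P}=\mathrm{NP}$.
\begin{itemize}
\item For the cut function of a hypergraph, the problem is NP-hard to
approximate within $2-\eps$. Hence the constant $2$ for symmetric
functions is optimal.
\item Hypergraph $k$-cut is NP-hard to approximate within any constant.
\item Minimum $k$-cut in graphs is NP-hard to approximate within some
constant larger than $1$.
\end{itemize}
The factor $2$ was previously known to be optimal in the value oracle
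model and under the Small-Set Expansion Hypothesis. Our reductions start
from {\sc 3-Sat} and are self-contained.
\end{abstract}

\section{Introduction}
Our subject is the following partition problem.

\medskip\noindent
{\sc Submodular $k$-way Partition} (\kSub). The input is a non-negative
submodular function $f$ on a finite set $V$, together with an integer $k$.
The task is to split $V$ into non-empty sets $A_1,\ldots,A_k$ with
$\sum_i f(A_i)$ as small as possible. We write \kSym{} for the case in
which $f$ is symmetric. Throughout, $k$ is part of the input.

\medskip\noindent
\textbf{Motivation and Related Problems:} Three special cases account for
much of the interest in this problem. In \GkC{} we delete edges of minimum
total weight so that at least $k$ components remain. In \HkP{} the value
$f(A)$ is the weight of the hyperedges that meet both $A$ and $V-A$, so a
split hyperedge is charged once for every part it meets. Both are instances
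of \kSym. In \HkC{} a split hyperedge is charged only once. This is an
instance of \kSub{} with a function that need not be symmetric
\cite{ZhaoNI05}.

Saran and Vazirani \cite{SaranV95} obtained the ratio $2-2/k$ for \GkC.
Greedy splitting gives the same ratio for \kSym, and the ratio $k-1$ for
\kSub{} \cite{Queyranne99,ZhaoNI05}. These were also the best ratios for
the \emph{multiway} versions, where $A_i$ must contain a given terminal
$s_i$, until Chekuri and Ene \cite{ChekuriE11} replaced them by $1.5-1/k$
and $2$ using a convex relaxation. They pointed out that no such relaxation
is apparent when the terminals are not fixed, and they singled out the
factor $2$ for \GkC{} as an important open problem.

There are two kinds of evidence that the factor $2$ is a real barrier.
Santiago \cite{Santiago20} proved it optimal for symmetric functions given
by a value oracle, which says nothing about explicit inputs. Manurangsi
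\cite{Manurangsi17} proved it optimal for graphs under the Small-Set
Expansion Hypothesis (SSEH) \cite{RaghavendraS10}. He also noted that the
APX-hardness of \GkC{} claimed in \cite{SaranV95} had no published proof.
We prove the following.

\begin{theorem}\label{thm:part}
For every $\eps>0$, it is NP-hard to approximate \HkP{} within $2-\eps$.
\end{theorem}

\begin{theorem}\label{thm:hcut}
It is NP-hard to approximate \HkC{} within any constant.
\end{theorem}

\begin{theorem}\label{thm:gcut}
There is an $\eps_0>0$ such that it is NP-hard to approximate \GkC{} within
$1+\eps_0$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:part} determines the approximation threshold of \HkP, and
hence of \kSym. It does the same for the symmetric case of the more general
problem of \cite{ZhaoNI05}, in which every part must meet a given set of
terminals. For graphs we fall short of the threshold: $\eps_0$ is very
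small, and the tight bound still depends on SSEH.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:part} also removes SSEH from a second tight
result of \cite{Manurangsi17}, the factor $2-\eps$ for {\sc Densest
At-Least-$k$-Subgraph} in weighted graphs. See Corollary~\ref{cor:dalks}.
\end{remark}

\subsection{Overview of the reductions and the main technical result}
Suppose we cut off $k$ vertices of degree $d$ as singletons. We pay $kd$
for the singletons, and between $0$ and $kd$ for the remaining part. To
obtain the factor $2$ we must make these two extremes indistinguishable. A
large ratio between the two values of the second term is not enough. We
prove the following statement.

\begin{theorem}\label{thm:union}
Fix $\eta>0$. Given a list of sets of a common size $d$ and an integer $k$,
it is NP-hard to distinguish the case in which some $k$ members of the list
have a union of size at most $\eta kd$ from the case in which every $k$
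members have a union of size at least $(1-\eta)kd$.
\end{theorem}

In the second case the sets must behave like random sets. Our source of
such behavior is the next theorem. Multisets carry the uniform
distribution, counted with multiplicity.

\begin{theorem}\label{thm:main}
Let $K=722$. For every $\xi>0$ there is a polynomial-time algorithm that
maps a 3-CNF formula to a set $\Lambda$ and a multiset $H$ of tuples in
$\Lambda^K$, each of whose $K$ coordinates is uniform on $\Lambda$, such
that the following hold.
\begin{itemize}
\item If the formula is satisfiable, there is a $\chi:\Lambda\to\{\pm1\}$
for which $\Ex_{y\in H}\prod_{i\in I}\chi(y_i)$ is within $\xi$ of $1/2$
when $I=[K]$, and within $\xi$ of $0$ for every other non-empty
$I\subseteq[K]$.
\item If it is unsatisfiable, then for all
$f_1,\ldots,f_K:\Lambda\to[-1,1]$,
$$\Big|\Ex_{y\in H}\prod_{i}f_i(y_i)-\prod_i\Ex f_i\Big|\le\xi.$$
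\end{itemize}
\end{theorem}

Theorem~\ref{thm:gcut} follows from this by a simple gadget. For
Theorem~\ref{thm:union} we take a long sequence of tuples of $H$ and sample
$t$ elements of $\Lambda$ from it. In the satisfiable case, spending
$K-1/2$ bits of information per tuple confines the sample to a set of
density about $2^{-t}$. In the unsatisfiable case the same budget buys less
than one bit per sampled element on average. An average bound does not
suffice, because the budget can be spent on rare events worth $t$ bits
each. We therefore use many widely separated values of $t$ at once, and
show that rare events can help at only a few of them. It matters here that
$K$ does not depend on $\xi$.

Theorem~\ref{thm:main} rests on polynomials in $m=O(\log n)$ variables over
a fixed field that have degree $\Omega(m)$ and yet are affine along every
direction of a small-bias set. The large degree leaves room to encode $n$
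bits. The special directions give tests with a constant number of queries
that are good samplers.

\subsection{Discussion and other related work}
Theorem~\ref{thm:main} is a quasi-random PCP in the sense of Khot
\cite{Khot06}, whose work followed the average-case results of Feige
\cite{Feige02}. Khot's reduction takes time $2^{n^\eps}$. The recent one of
Hair and Sahai \cite{HairS26} is faster but still superpolynomial. From
Khot we take the plan of querying Hadamard encodings along a line, with
rank-one noise. The gadget in Section~\ref{sec:graph} is in the spirit of
the bisection reductions of \cite{Feige02,Khot06}.

Chekuri and Li \cite{ChekuriL20} reduced {\sc Densest $k$-Subgraph} to
\HkC, which rules out constant ratios under stronger assumptions. We use
their device of adding a root to every hyperedge. Alon et al.\
\cite{AlonAMMW11} amplified gaps for {\sc Densest $k$-Subgraph} under
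average-case assumptions. Recent preprints prove NP-hardness of
approximation for uniform sparsest cut \cite{OpenAI26}, for bisection
\cite{Bonnet26}, and for {\sc Densest $k$-Subgraph} (a result of Czupor, as
reported in \cite{Rashkovits26}). We do not use them. A ratio for those
problems does not by itself fix the location of the gap, which is what
Theorems~\ref{thm:part} and~\ref{thm:gcut} require. See \cite{LMT26} for
recent conditional results on {\sc Densest At-Least-$k$-Subgraph}.

Several ideas in Section~\ref{sec:main} have precedents. Small-bias
directions were used for low-degree testing in \cite{BSVW03}, and codes
defined by low degree on a sparse family of lines appear in \cite{DLZ23}.
Our dimension count is a Hilbert series inequality of the kind used by
Fr\"oberg \cite{Froberg85}. The local correction argument follows the
pattern of \cite{DELLM22}, and the identities we test are a form of
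sum-check \cite{LFKN92}. Other recent PCPs bundle many auxiliary
polynomials into one table \cite{ABSSW25}, or exploit testable codes with
multiplication and symmetry \cite{GayJ26}. Our decoding step is a direct
product argument in the style of \cite{FeigeK00,IKW12}.

\section{Hypergraph $k$-way Partition}\label{sec:hyper}
We first note that Theorem~\ref{thm:union} gives both hypergraph results.

\begin{proof}[Proof of Theorems~\ref{thm:part} and~\ref{thm:hcut}]
Create a vertex for each member of the list, and one further vertex, the
root. For each element of the universe, create a hyperedge consisting of
the root and the members that contain the element. For a set $A$ of members
let $u(A)$ be the size of their union. If $A_0,\ldots,A_k$ is a partition
with the root in $A_0$, then
$$f(A_i)=u(A_i)\quad(i\ge1),\qquad f(A_0)=u(A_1\cup\cdots\cup A_k).$$
The second quantity is also the number of split hyperedges. As $u$ is
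monotone, for both objectives we may take $A_1,\ldots,A_k$ to be
singletons. With $k+1$ parts, the optimum of \HkP{} is therefore either at
most $(1+\eta)kd$ or at least $(2-\eta)kd$. That of \HkC{} is either at
most $\eta kd$ or at least $(1-\eta)kd$.
\end{proof}

We now derive Theorem~\ref{thm:union} from Theorem~\ref{thm:main}.
Logarithms are to base $2$, and $\kappa=1/(16K)$. Given $\eps>0$, choose
constants in the following order:
\begin{itemize}
\item a large integer $s$;
\item a large multiple $t_1$ of $32K$, and then $t_{i+1}=t_i^4$ for $i<s$;
\item a large even integer $T$, and finally a small $\xi>0$.
\end{itemize}
Let $(\Lambda,H)$ be given by Theorem~\ref{thm:main}. For $x\in H^T$ and
$i\in[s]$, define a distribution $w_i(x,\cdot)$ on $\Lambda^{t_i}$ as
follows. Pick a random sequence of $t_i$ distinct positions of $x$, and
output an independent random coordinate of the tuple in each of these
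positions.

\begin{lemma}\label{lem:scales}
Suppose the formula is unsatisfiable, and let $B_i\subseteq\Lambda^{t_i}$
have density at most $2^{-(1-\kappa)t_i}$ for each $i$. Then
$$\cX=\Big\{x\in H^T:\ \frac1s\sum_i w_i(x,B_i)\ge\eps\Big\}$$
has density at most $2^{-(K-3/8)T}$.
\end{lemma}

\begin{proof}
Suppose not, and let $(X_1,\ldots,X_T)$ be uniform on $\cX$. This sequence
is exchangeable. Write $\KL(\cdot)$ for relative entropy with respect to
the uniform distribution, and put $t=t_s$.

We first make the sequence nearly independent by conditioning, as in
\cite{RaghavendraT12}. Let $a_j$ be the expected value of $\KL$ for the law
of $X_{j+1}$ given $X_1,\ldots,X_j$. The numbers $a_0,\ldots,a_{T-1}$ are
non-decreasing and their sum is at most $(K-3/8)T$. Hence $a_j\le K-5/16$
for $j\le\sqrt T+t$, and some $j\le\sqrt T$ has
$a_{j+t}-a_j\le Kt/\sqrt T$. Let $\nu$ be the law of $X_{j+1}$ given the
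prefix $X_1,\ldots,X_j$. The conditional law of
$(X_{j+1},\ldots,X_{j+t})$ has expected relative entropy
$\sum_{i<t}(a_{j+i}-a_j)\le Kt^2/\sqrt T$ with respect to
$\nu^{\otimes t}$. Also, $\KL(\nu)\le K-1/4$ with probability at least
$\kappa$. By the inequalities of Markov and Pinsker we can fix a prefix for
which $\KL(\nu)\le K-1/4$ and the next $t$ terms are within total variation
distance $\eps/4$ of $\nu^{\otimes t}$.

Let $\mu$ be the law of a random coordinate of a sample from $\nu$. The
inequality defining $\cX$ holds for every sequence in $\cX$ with this
prefix, and $t$ random positions avoid the prefix with probability at least
$1-\eps/4$. Thus
\begin{equation}\label{eq:large}
\frac1s\sum_i\mu^{\otimes t_i}(B_i)\ge\eps/2.
\end{equation}

Let $L(y)=\log(|\Lambda|\mu(y))$. Since the coordinates of $H$ are uniform,
$\Ex_\mu L=\KL(\mu)\le K$. The negative part of $L$ has mean less than $1$
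under $\mu$, so $\Ex_\mu|L|\le K+2$. Let $L_i$ be $L$ truncated to
$[-\sqrt{t_i},\sqrt{t_i}]$. The uniform mean of $2^{L_i}$ is at most
$1+2^{-\sqrt{t_i}}$. The variational formula for relative entropy and
Theorem~\ref{thm:main} give
\begin{align*}
K\Ex_\mu L_i&\le\KL(\nu)+\log\Ex_{y\in H}\prod_{l=1}^K2^{L_i(y_l)}\\
&\le K-\tfrac14+\log\big((1+2^{-\sqrt{t_i}})^K+\xi2^{K\sqrt{t_i}}\big)
\ \le\ K-\tfrac18 .
\end{align*}
That is, $\Ex_\mu L_i\le1-2\kappa$. Let $L_i'$ equal $L$ where
$\sqrt{t_i}<L\le t_i^2$, and $0$ elsewhere. These $s$ ranges are disjoint,
so $\sum_i\Ex_\mu L_i'\le K+2$.

Draw $t_i$ independent samples from $\mu$ and consider three events.
\begin{itemize}
\item The values of $L_i$ sum to more than $(1-3\kappa/2)t_i$. As $L_i$ has
variance at most $(K+2)\sqrt{t_i}$, this has probability
$O(1/\sqrt{t_i})$.
\item The values of $L_i'$ sum to more than $\kappa t_i/4$. This has
probability at most $4\Ex_\mu L_i'/\kappa$.
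\item Some sample has $L>t_i^2$. This has probability at most $(K+2)/t_i$.
\end{itemize}
Outside these events, $\mu^{\otimes t_i}$ is at most
$2^{(1-5\kappa/4)t_i}$ times the uniform distribution, and so it gives mass
at most $2^{-\kappa t_i/4}$ to $B_i$. The left side of \eqref{eq:large} is
therefore at most $4(K+2)/(\kappa s)+O(1/\sqrt{t_1})$. This is a
contradiction when $s$ and $t_1$ are large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:union}]
By repeating all tuples we may assume that $2^K|\Lambda|$ divides $|H|$.
Set
$$k=2^{-(K-1/2)T}|H|^T\ge2^{T/2}|\Lambda|^T,\qquad
\tau_i=k\,2^{(1-\kappa/2)t_i}|\Lambda|^{-t_i}\ge1.$$
Let $p$ be a prime of polynomial size that exceeds both $|H|^T$ and
$\eps^{-1}\sum_i\tau_i|\Lambda|^{t_i}$. Identify the sequences $x\in H^T$
with distinct residues modulo $p$.

We first build a weighted universe. For each $i$ and each
$y\in\Lambda^{t_i}$ it contains a \emph{block}, which is a copy of
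$\mathbb Z_p^2$ with total weight $\tau_i/s$ spread evenly. The list has
one set $A_x$ for each $x\in H^T$. In block $(i,y)$ it contains the pairs
$(a,b)$ with
$$(ax+b)\bmod p<\lfloor p\,w_i(x,y)/\tau_i\rfloor.$$
Within a block these sets are pairwise independent events. The total weight
of $A_x$ lies in $[1-\eps,1]$, and we add a private element to make it
exactly $1$. The weights have a common denominator $d$ of polynomial size,
so we may replace each element by the appropriate number of unweighted
copies.

Suppose the formula is satisfiable, and let $Y=\chi^{-1}(1)$. Then $Y$ has
density at most $(1+\xi)/2$. The fraction of $H$ contained in $Y^K$ is at
least $\frac32 2^{-K}-\xi\ge2^{-(K-1/2)}$. So there are $k$ sequences $x$
made up entirely of such tuples. Their sets meet only blocks with
$y\in Y^{t_i}$. These blocks have total weight at most
$2k\,2^{-\kappa t_1/2}\le\eps k$, and the union has weight at most
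$2\eps k$.

Suppose the formula is unsatisfiable, and let $C$ be any set of $k$
sequences. Let $B_i$ consist of those $y$ with
$\sum_{x\in C}w_i(x,y)>\eps\tau_i$. Then $|B_i|\le k/(\eps\tau_i)$, so
Lemma~\ref{lem:scales} applies and gives $|\cX|\le2^{-T/8}k\le\eps k$.
Counted with multiplicity, the sets $A_x$ with $x\in C$ therefore put
weight at most $2\eps k$ in the blocks with $y\in B_i$. In any other block
the probabilities of the events sum to at most $\eps$. By pairwise
independence, their union has at least $1-\eps$ times that sum as its
probability. Hence the whole union has weight at least $(1-3\eps)k$. Take
$\eps=\eta/3$.
\end{proof}

In {\sc Densest At-Least-$k$-Subgraph} one seeks a set of at least $k$
vertices that maximizes the induced edge weight divided by the number of
vertices.

\begin{corollary}\label{cor:dalks}
In weighted graphs this problem is NP-hard to approximate within any factor
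smaller than $2$.
\end{corollary}

\begin{proof}
Keep the notation above. Take a vertex for each $x\in H^T$, and
$c_i=\lceil\eps k2^{t_i}/(s|\Lambda|^{t_i})\rceil$ copies of each
$y\in\Lambda^{t_i}$. Join $x$ to each copy of $y$ with weight
$w_i(x,y)/(sc_i)$, so that $x$ has degree $1$. As in \cite{Manurangsi17},
add an isolated edge of weight $k$. In the satisfiable case, the $k$
sequences above, the copies of the sets $Y^{t_i}$ and the isolated edge
span weight $2k$ on at most $(1+4\eps)k+2$ vertices.

In the unsatisfiable case consider any $N\ge k$ vertices. They span weight
at most $N+k$, which is at most $(1+\eps)N$ if $N\ge k/\eps$. Otherwise let
$B_i$ consist of those $y$ with more than $\eps c_i$ chosen copies. Its
density is at most $s\eps^{-3}2^{-t_i}$, so Lemma~\ref{lem:scales} applies.
The weight spanned is then at most $k+2\eps N+|\cX|\le(1+3\eps)N$.
\end{proof}

\section{Graph $k$-way Cut}\label{sec:graph}
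Let $h(b)=|b_1+\cdots+b_K|/K$ on $\{\pm1\}^K$, extended multilinearly to
$[-1,1]^K$. Let $h_0$ be its constant coefficient and $2p$ the coefficient
of $b_1\cdots b_K$. The second difference of $j\mapsto|K-2j|$ is $4$ at
$K/2$ and $0$ elsewhere. It follows that
$$2p=(-1)^{K/2-1}\,\frac{2^{2-K}}{K}\binom{K-2}{K/2-1}.$$
Since $K/2$ is odd, $0<p<1/2$. Constants hidden in $O(\xi)$ depend only on
$K$.

\begin{proof}[Proof of Theorem~\ref{thm:gcut}]
Choose a random pair $(u,y)\in H\times\Lambda$ as follows. The tuple $u$ is
uniform. With probability $p$ the element $y$ is a random coordinate of
$u$, and otherwise it is uniform in $\Lambda$. Let $n$ be a sufficiently
large, polynomially bounded multiple of $4|H||\Lambda|$. Make $n/(2|H|)$
copies of each $u$ and $n/(2|\Lambda|)$ copies of each $y$, and spread the
probability of $(u,y)$ evenly over the edges between their copies. Every
vertex has degree $2/n$, and every edge has weight at most
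$4|H||\Lambda|/n^2$.

Put $k=n/2+1$, and let $W$ be the least weight of the edges touching a set
of $n/2$ vertices. Making the vertices of that set singletons gives a
$k$-cut of weight $W$. Conversely, in any $k$-partition the parts of size
at most $\sqrt n$ cover at least $n/2-\sqrt n$ vertices, and the edges
inside them weigh at most $4|H||\Lambda|/\sqrt n$. So for large $n$ the
minimum $k$-cut is within $\xi$ of $W$.

Given a set of $n/2$ vertices, let $G(u)$ and $F(y)$ be the averages of its
$\pm1$ indicator over the copies of $u$ and of $y$. Put $a=\Ex F=-\Ex G$.
The weight touching the set is $(3-\Gamma)/4$, where
$$\Gamma=\Ex[G(u)F(y)]=-(1-p)a^2+p\Ex_{u\in H}\Big[G(u)\cdot\frac1K\sum_iF(u_i)\Big].$$

In the unsatisfiable case, Jensen's inequality and Theorem~\ref{thm:main}
bound the last expectation by
$$\Ex_u h(F(u_1),\ldots,F(u_K))\le h(a,\ldots,a)+O(\xi)\le h_0+|a|+O(\xi).$$
Thus $\Gamma\le ph_0+p|a|-a^2/2+O(\xi)\le ph_0+p^2/2+O(\xi)$.

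In the satisfiable case take $F=\chi$, and let $G(u)\in\{0,\pm1\}$ be the
sign of $\sum_i\chi(u_i)$. The sign is an odd function and $K$ is even, so
$F$ and $G$ both have mean $O(\xi)$. Moving $O(\xi n)$ vertices gives a set
of size $n/2$ with $\Gamma\ge p(h_0+p)-O(\xi)$.

The two values of $W\le1$ are thus separated by $p^2/8-O(\xi)$, which is a
positive constant when $\xi$ is small.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}
This section proves Theorem~\ref{thm:main}. We begin with notation. Let
$\F$ be the field of size $q=2^e$, where $e$ is a large constant. A
\emph{direction set} in an $\F$-vector space $Z$ is a multiset $D$ of
non-zero vectors that is invariant under non-zero scalars. A
\emph{$D$-line} is a map $t\mapsto z+tv$ with $v\in D$. We say that $D$ has
\emph{bias} $\lambda$ if every non-trivial additive character has mean at
most $\lambda$ in absolute value on $D$. In that case, for uniform $z\in Z$
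and $v\in D$,
\begin{equation}\label{eq:mix}
\Ex f(z)f'(z+v)\le\Ex f\cdot\Ex f'+\lambda\|f\|_2\|f'\|_2 .
\end{equation}

Let $\cR$ be the ring $\F\otimes_{\F_2}\F$. Its elements are $e\times e$
matrices over $\F_2$, so each has a rank. The maps
$a\otimes b\mapsto ab^{2^i}$, $0\le i<e$, give a ring isomorphism
$\cR\cong\F^e$; we call them the \emph{components}. Let $\cP_d$ be the
$\cR$-span of the functions $t\mapsto t^a\otimes t^b$ on $\F$ with
$0\le a,b\le d$. It is invariant under affine changes of $t$, and
$\cP_d\cP_{d'}\subseteq\cP_{d+d'}$. It is the direct product of its
components, which are $\F$-linear codes of dimension at most $(d+1)^2$.
Call a sequence in $\F$ \emph{generic} if the values at any $16$ of its
terms determine a member of $\cP_3$.

\begin{prop}\label{prop:code}
A non-zero member of $\cP_d$ has at most $2d\sqrt q$ zeros. A random
sequence of length $38$ is generic with probability $1-O(e/\sqrt q)$.
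\end{prop}

\begin{proof}
Component $i$ is spanned by the functions $t^{a+2^ib}$. If $i\le e/2$ they
have degree at most $2d\sqrt q$. Otherwise the same holds after raising to
the power $2^{e-i}$ and using $t^q=t$. For the second claim, fix a
component and $16$ terms of the sequence. Consider the codewords that
vanish at the terms seen so far. As long as this space is non-zero, the
next term lowers its dimension with probability at least $1-6/\sqrt q$. Now
take a union bound.
\end{proof}

The proof has two key lemmas. The first provides a linear test that few
tables of low rank can pass. For a symbol
$(Q_0,\ldots,Q_m)\in\cR^{m+1}$, its \emph{rank} is that of $Q_m$.

\begin{lemma}\label{lem:test}
For every $r\ge2$ and every large enough $q$ there is a $\gamma>0$ with the
following property. From a 3-CNF formula one can construct, in polynomial
time, an $\F$-space $Z$, a direction set $D$ of bias $1/q$, and an alphabet
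$\Sigma=\cR^{m+1}$, all of polynomial size, and a test with polynomially
many equally likely runs. The test reads a table $U:Z\to\Sigma$ at $18$
points, each uniformly distributed. It accepts if the values lie in an
$\F_2$-subspace determined by the run.
\begin{itemize}
\item If the formula is satisfiable, there is a table that is always
accepted, lies in $\cP_3^{m+1}$ on every $D$-line, and has rank $1$ on at
least a $1-6/q$ fraction of $Z$.
\item If it is unsatisfiable, every table accepted with probability at
least $1-\gamma$ satisfies
$$\Pr_z[U(z)\ne0\text{ and }\rank U(z)\le r]\le2^{r+4}/q.$$
\end{itemize}
\end{lemma}

\paragraph{The construction:} Let $N$ be a large even constant, and split
the \emph{positions} $[N]$ into $A=[N/2]$ and $B=[N]-A$. Let $\Sigma^*$ be
the $\F_2$-dual of $\Sigma$, and put $\Lambda=(Z\times\Sigma^*)^N$. We
write its elements as pairs $(z,\ell)$, where $z\in Z^N$ and $\ell$ is a
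functional on $\Sigma^N$. The $K=19\cdot38$ coordinates of a tuple of $H$
are indexed by a \emph{class} $g\in\{0,\ldots,18\}$ and by $i\in[38]$. They
are drawn as follows.

\begin{enumerate}
\item Choose $z^0,\ldots,z^{18}\in Z^N$, independently in each position.
For $j\in A$, all the $z^g_j$ are equal to one uniform point. For $j\in B$,
the points $z^1_j,\ldots,z^{18}_j$ are the queries of a run of the test,
and $z^0_j$ is an independent uniform point.
\item Choose independent uniform $v^g\in D^N$ and $t_{g,i}\in\F$, and put
$z^{g,i}=z^g+t_{g,i}v^g$.
\item Call a family $P=(P^g_j)$ of members of $\cP_3^{m+1}$ \emph{valid} if
$P^g_j(0)$ does not depend on $g$ for $j\in A$, and run $j$ accepts
$P^1_j(0),\ldots,P^{18}_j(0)$ for $j\in B$. The valid families form an
$\F_2$-space. Put $\ev(P)=(P^g(t_{g,i}))_{g,i}\in(\Sigma^N)^K$, and let
$M(P)\in\cR$ be the last coordinate of $P^1_N(0)$.
\item Choose uniform $\F_2$-linear functionals $\alpha,\beta$ on $\F$. If
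all $19$ sequences $(t_{g,i})_i$ are generic, choose $\ell=(\ell_{g,i})$
uniformly subject to
$$\ell(\ev(P))=(\alpha\otimes\beta)(M(P))\quad\text{for all valid }P.$$
This is possible because $\ev$ is injective. Otherwise choose $\ell$
uniformly.
\item Output the $K$ pairs $(z^{g,i},\ell_{g,i})$, after applying an
independent random permutation of the positions to each.
\end{enumerate}

Since $q$ and $N$ are constants, this distribution is uniform on a multiset
of polynomial size. Fix the outcome of the first two steps and suppose that
the sequences are generic. Then for $a\in(\Sigma^N)^K$,
\begin{equation}\label{eq:char}
\Ex(-1)^{\ell(a)}=
\begin{cases}2^{-\rank M(P)}&\text{if $a=\ev(P)$ for a valid $P$,}\\
0&\text{otherwise.}\end{cases}
\end{equation}
No non-zero $\ev(P)$ is supported on a single index $(g,i)$. So each
$\ell_{g,i}$ is uniform given the points, and each coordinate of $H$ is
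uniform on $\Lambda$.

\paragraph{The provers:} Let $f_{g,i}:\Lambda\to[-1,1]$ be invariant under
permutations of the positions, and expand
$f_{g,i}(z,\ell)=\sum_{a\in\Sigma^N}\hat f_{g,i}(z;a)(-1)^{\ell(a)}$.
Prover $g$ receives $z^g$. It chooses $v^g$ and the $t_{g,i}$ as in Step~2,
and picks one of the two halves of $[38]$ at random. For each of the $19$
indices $i$ in that half, it independently draws $a_i$ with probability
$\hat f_{g,i}(z^{g,i};a_i)^2$, and aborts with the remaining probability.
If these $19$ parameters are generic and some $P^g\in(\cP_3^{m+1})^N$ has
$P^g(t_{g,i})=a_i$ for all of them, it answers $P^g$. Otherwise it aborts.

\begin{lemma}\label{lem:provers}
Fix $r\ge2$ and $\eta>0$. Let $q$ be large enough, and then let $N$ be
large enough. If the formula is unsatisfiable, then with probability at
most $\eta$ the answers form a non-zero valid family $P$ with
$\rank M(P)\le r$.
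\end{lemma}

The two lemmas are proved in Sections~\ref{sec:test} and~\ref{sec:provers}.
We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $o(1)$ tends to $0$ as $q$ grows, uniformly in $N$ and in the formula.

Suppose the formula is satisfiable, and let $U$ be the table of
Lemma~\ref{lem:test}. Define
$\chi(z,\ell)=(-1)^{\ell(U(z_1),\ldots,U(z_N))}$, which is not affected by
Step~5. The family $\bar P^g_j(t)=U(z^g_j+tv^g_j)$ is valid. With
probability $1-o(1)$ the sequences are generic, $M(\bar P)$ has rank $1$,
and $U$ is non-zero at $z^0_1$ and at every $z^{g,i}_1$. Assume this.

Let $I$ be a non-empty set of indices, and let $a$ agree with $\ev(\bar P)$
on $I$ and vanish elsewhere. Suppose $a=\ev(P)$ with $P$ valid. In each
class, $I$ contains or misses at least $16$ indices, so $P^g$ is $\bar P^g$
or $0$. Agreement in position $1$ forces the same alternative in all
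classes. All entries of $\ev(\bar P)$ are non-zero, so $I$ consists of all
the indices. By \eqref{eq:char}, the correlation of $\chi$ on $I$ is $1/2$
for this $I$ and $0$ for every other. This proves the first claim.

Suppose now that the formula is unsatisfiable. Because of Step~5, we may
average each $f_{g,i}$ over permutations of the positions. By
\eqref{eq:char}, the expectation of $\prod f_{g,i}$ over $H$ is
$$o(1)+\Ex\Big[\mathbf 1_{\text{generic}}\sum_{P\text{ valid}}
2^{-\rank M(P)}\prod_{g,i}\hat f_{g,i}\big(z^{g,i};P^g(t_{g,i})\big)\Big].$$

In the term $P=0$ we can drop the indicator at a cost of $o(1)$. Averaging
over the parameters then gives a product of the averages of
$\hat f_{g,i}(\,\cdot\,;0)$ along the lines $z^g+tv^g$. The direction set
$D^N$ has bias $1/q$, and two parameters coincide with probability $1/q$.
By \eqref{eq:mix}, each line average has mean $\Ex f_{g,i}$ and variance at
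most $2/q$. So this term contributes $\prod\Ex f_{g,i}+o(1)$.

In the other terms, apply $|xy|\le(x^2+y^2)/2$ to the two halves of each
class. This bounds their total absolute value by the expectation of
$2^{-\rank M(P)}$ on the event that the provers answer with a non-zero
valid $P$. By Lemma~\ref{lem:provers} this is at most $2^{-r}+\eta$.
Choosing $r$ and $\eta$, then $q$, and then $N$ makes the total error at
most $\xi$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:test}}\label{sec:test}
We start from two facts of a known kind, which are proved in
Appendix~\ref{app}. For the first, compare \cite{KhotS14,GRT26}. The second
is a bound for random quasi-cyclic codes, as in \cite{BazziM06}. Let
$\sigma$ be the cyclic shift of $\F^m$, so that $\sigma e_i=e_{i+1}$, and
put $\lambda=1/(32q)$.

\begin{prop}\label{prop:rank}
For fixed $r\ge2$, one can map a 3-CNF formula in polynomial time to a
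subspace $\cM\subseteq\F_2^{n\times n}$ with the following property. If the
formula is satisfiable, $\cM$ contains a matrix of rank $1$. Otherwise
every non-zero matrix in the $\F$-span of $\cM$ has rank greater than $r$.
\end{prop}

\begin{prop}\label{prop:dirs}
For every large power of two $m$, one can find in time $2^{O_q(m)}$ a
$\sigma$-invariant direction set $S$ in $\F^m$ of bias $\lambda$ and size
$O_q(m)$.
\end{prop}

Call a function on $\F^m$ \emph{$S$-affine} if it has degree at most $1$ on
every $S$-line. Write $\Delta_if(x)=f(x+e_i)-f(x)$ and
$\Delta_J=\prod_{i\in J}\Delta_i$. The next proposition is the reason that
the reduction has polynomial size.

\begin{prop}\label{prop:basis}
For a suitable $m=O_q(\log n)$ one can find, in polynomial time, a set
$J\subseteq[m]$ and $S$-affine functions $u_a,\phi_a:\F^m\to\F$,
$a\in[n]$, such that $\Delta_J(u_a\phi_b)$ is the constant $1$ if $a=b$ and
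the constant $0$ otherwise.
\end{prop}

\begin{proof}
For $v\in S$ and $2\le i<q$, consider the operator that sends $f$ to the
coefficient of $t^i$ in the interpolation polynomial of $t\mapsto f(x+tv)$.
It is a linear combination of translations. It kills the terms of $f(x+tv)$
of degree $0$ and $1$ in $t$, so it lowers the total degree by at least
$2$. There are at most $Cm$ such operators, with $C=O_q(1)$, and their
common kernel consists of the $S$-affine functions.

For a translation-invariant space $V$ of multilinear polynomials, let $V_j$
be the subspace of degree at most $j$. Put $h(V)=\sum_{j\ge0}\tau^j\dim V_j$,
where $0<\tau<1$. Each operator maps $V_j$ into $V_{j-2}$. Its kernel $V'$
on $V$ is translation-invariant and has
$\dim V'_j\ge\dim V_j-\dim V_{j-2}$, so $h(V')\ge(1-\tau^2)h(V)$. Start
from all multilinear polynomials and apply the operators one at a time. If
$s$ is the largest degree in the final space $V$, then
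$$(1-\tau^2)^{Cm}(1+\tau)^m\le(1-\tau)h(V)\le\sum_{j\le s}\binom mj\tau^j
\le2^s(1+\tau/2)^m.$$
Taking $\tau$ to be a small constant shows that $s=\Omega_q(m)$.

By linear algebra, find $f\in V$ of degree $s$. Scale it so that a monomial
$x_J=\prod_{i\in J}x_i$ with $|J|=s$ has coefficient $1$. For
$I\subseteq J$ of size $\lfloor s/2\rfloor$, put $u_I=\Delta_{J-I}f$ and
$\phi_I=\Delta_If$. The product $u_I\phi_{I'}$ has degree at most $s$, so
$\Delta_J$ maps it to its coefficient of $x_J$. Now $u_I$ involves no
variable of $J-I$, and $\phi_{I'}$ involves no variable of $I'$. Hence this
coefficient vanishes unless $I'\subseteq I$, that is, $I'=I$, and in that
case it is $1$. Choose $m$ so that there are at least $n$ sets $I$.
\end{proof}

In particular, the $u_a$ are linearly independent. Consider a non-zero
$S$-affine function, and a point of its support. A step in a random
direction of $S$ stays in the support with probability at least
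$1-1/(q-1)$. By \eqref{eq:mix},
\begin{equation}\label{eq:dist}
\text{a non-zero $S$-affine function vanishes on at most a $3/q$ fraction
of $\F^m$.}
\end{equation}

\paragraph{The identities:} Let $Z=(\F^m)^4$ and $D=S^4$, which has bias
$\lambda$. Write points as $(x,y)$, with $x=(x_1,x_2)$ and $y=(y_1,y_2)$.
For $w\in\cR^{n\times n}$ put
$$M_w(y)=\sum_{a,b}w_{ab}\cdot\big(u_a(y_1)\otimes u_b(y_2)\big).$$
Let $\Pi$ be a linear projection of $\F_2^{n\times n}$ onto $\cM$, let
$E_{ab}$ be the matrix units, and put
$$\Phi(x,y)=\sum_{a,b}\big(\phi_a(x_1)\otimes\phi_b(x_2)\big)\,M_{\Pi E_{ab}}(y).$$
On $D$-lines, $M_w$ lies in $\cP_1$ and $\Phi$ lies in $\cP_2$. Let
$\nabla_i$ apply $\Delta_i$ in $x_1$ and then in $x_2$. Let $\Omega_i$ be
$\nabla_1$ if $i\in J$, and the identity otherwise. With
$\sigma x=(\sigma x_1,\sigma x_2)$, we impose the following on a table
$U=(Q_0,\ldots,Q_m)$:
\begin{align}
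Q_0(x,y)&=Q_m(y,x)\,\Phi(x,y),\label{id1}\\
Q_i(x,y)&=(\Omega_iQ_{i-1})(\sigma x,y)\qquad\text{for all }i\in[m],\label{id2}\\
Q_m(x,y)&=Q_m(\sigma x,y),\label{id3}\\
Q_m(x,y)&=Q_m(x+(\theta_1e_1,\theta_2e_1),y)\qquad(\theta_1,\theta_2\in\F).\label{id4}
\end{align}
We count \eqref{id2} as one identity, so there are $q^2+3$ in all. Each
reads $U$ at no more than five points. Induction shows that \eqref{id2} is
equivalent to
$Q_i(x,y)=\big(\prod_{j\in J,\,j\le i}\nabla_jQ_0\big)(\sigma^ix,y)$. In
particular $Q_m=\nabla_JQ_0$, where $\nabla_J=\prod_{j\in J}\nabla_j$.

\begin{prop}\label{prop:exact}
If the formula is satisfiable, the identities have a solution that lies in
$\cP_3^{m+1}$ on all $D$-lines and has rank $1$ on at least a $1-6/q$
fraction of $Z$. Otherwise every non-zero solution has rank greater than
$r$ on at least a $1-12\cdot2^r/q$ fraction of $Z$.
\end{prop}

\begin{proof}
Let $w\in\cM$ have rank $1$. Put $Q_0=M_w(x)\Phi(x,y)$, and define the
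other $Q_i$ by \eqref{id2}. Proposition~\ref{prop:basis} gives
$Q_m=M_{\Pi w}(y)=M_w(y)$, so all the identities hold. The claim about
lines holds because $S$ is $\sigma$-invariant. Also $M_w$ is the tensor
product of two non-zero $S$-affine functions, so \eqref{eq:dist} gives the
claim about rank.

Now take any non-zero solution. By \eqref{id3} and \eqref{id4}, $Q_m$ is
invariant under all translations of $x$, so $Q_m(x,y)=M(y)$ for some $M$.
Evaluating $Q_m=\nabla_J(M(x)\Phi(x,y))$ at $x=0$ shows that $M=M_w$ for
some $w$ in the $\cR$-span of $\cM$. If $w=0$, then \eqref{id1} and
\eqref{id2} give $U=0$. So some component of $w$ is a non-zero matrix in
the $\F$-span of $\cM$. If the formula is unsatisfiable, this matrix has
rank greater than $r$. A component maps simple tensors to matrices of rank
at most one. Hence $w$ has rank greater than $r$ as an element of
$\F^n\otimes_{\F_2}\F^n$.

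Let $V$ be the $\F$-span of the $u_a$. We have shown that
$M=\sum_{l\le r'}f_l\otimes g_l$ with $r'>r$, where each of $(f_l)$ and
$(g_l)$ is an $\F_2$-independent family in $V$. By \eqref{eq:dist}, the
values $f_1(y_1),\ldots,f_{r+1}(y_1)$ are $\F_2$-independent except with
probability $2^{r+1}\cdot3/q$. In that case $M(y_1,\cdot)\in\F\otimes V$
has rank greater than $r$. Repeating the argument for $y_2$ completes the
proof.
\end{proof}

\paragraph{Local correction:} A line is \emph{good} for a table if the
restriction to it lies in $\cP_3^{m+1}$, and \emph{bad} otherwise. Let
$\dist$ denote relative Hamming distance.

\begin{prop}\label{prop:ltc}
Let $\delta$ be small enough in terms of $q$. Suppose that at most a
$\delta$ fraction of the $D$-lines are bad for $U$. Then there are a table
$U'$ with $\dist(U,U')\le\delta$ and a direction set $D'\subseteq D$ of
density at least $1-20q\delta$ such that all $D'$-lines are good for $U'$.
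\end{prop}

\begin{proof}
We use the following fact about arrays $G:\F^2\to\Sigma$.
\begin{quote}
$(*)$ If all rows and columns of non-zero index are good, then some value
at $(0,0)$ makes both row $0$ and column $0$ good. It is the only value
that makes either of them good.
\end{quote}
It suffices to check this in each component. There the code has distance at
least $2$, which gives uniqueness, and its words satisfy a relation
$h(0)=\sum_{t\ne0}c_th(t)$. The value $\sum_{s,t\ne0}c_sc_tG(s,t)$ turns
row $0$ into a linear combination of the other rows, and does the same for
column $0$.

Let $d_v(U)$ be the fraction of bad lines in direction $v$, and let
$D'=\{v\in D:d_v(U)\le1/(20q)\}$. This set has the required density, and it
has bias $2\lambda$ when $\delta$ is small. From now on directions are
drawn from $D'$. Let $\mu(\cdot)=\Ex_vd_v(\cdot)$, so that
$\mu(U)\le\delta$. Choose $U'$ to minimize $\mu(U')+\frac q2\dist(U,U')$,
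and put $\mu=\mu(U')$. Then $\mu\le\delta$ and $\dist(U,U')\le2\delta/q$.
Hence $d_v(U')\le1/(20q)+2\delta\le1/(10q)$ for all $v\in D'$. Let $b(z)$
be the fraction of directions whose line through $z$ is bad for $U'$, so
that $\Ex b=\mu$.

Fix $z$. Let $\pi_a$ be the fraction of directions whose line through $z$
is good when $U'(z)$ is replaced by $a$. Then $\sum_a\pi_a\le1$ and
$\pi_{U'(z)}=1-b(z)$. The replacement lowers $\mu$ by
$q(\pi_a-\pi_{U'(z)})/|Z|$, so minimality gives $\pi_a\le3/2-b(z)$. For
$a\ne U'(z)$ we also have $\pi_a\le b(z)$, and thus $\pi_a\le3/4$.
Therefore $\sum_a\pi_a^2\le1-b(z)/4$. Apply $(*)$ to
$G(s,t)=U'(z+sv+tv')$ for independent $v,v'$. A union bound over the rows
and columns of non-zero index gives
$$b(z)/4\le1-\sum_a\pi_a^2\le2q\Ex_vb(z+v).$$
Multiply by $b(z)$, average over $z$, and use \eqref{eq:mix}. We get
$\|b\|_2^2\le8q(\mu^2+2\lambda\|b\|_2^2)$, that is,
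$\|b\|_2^2\le16q\mu^2$.

Next suppose that the line $(z,v)$ is bad. By $(*)$, for every $v'$ either
some line $(z+tv',v)$ with $t\ne0$ is bad, or some line $(z+sv,v')$ is bad.
We bound the first event by applying \eqref{eq:mix} for each fixed $v$.
This gives
$$\mu\le q\Ex_v\big[d_v(U')^2+2\lambda d_v(U')\big]+q\|b\|_2^2
\le\mu/4+16q^2\mu^2.$$
As $\mu\le\delta$ is small, $\mu=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
The test runs one of $q^2+4$ subtests, chosen at random. For each identity
there is a subtest that checks it at a uniform point. The last subtest
picks a random $D$-line and $17$ independent parameters, and checks that
the values extend to a member of $\cP_3^{m+1}$. Queries are repeated to
bring their number to $18$. The first claim follows from
Proposition~\ref{prop:exact}.

Suppose $U$ is accepted with probability at least $1-\gamma$. The
components of $\cP_3$ have dimension at most $16$, so a bad line is
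detected with probability at least $q^{-17}$. Hence
Proposition~\ref{prop:ltc} applies with $\delta=O_q(\gamma)$. The table
$U'$ violates each identity on an $O_q(\gamma)$ fraction of $Z$.

Let $D''$ consist of those directions of $D'$ whose images under
$(x,y)\mapsto(\sigma x,y)$ and $(x,y)\mapsto(y,x)$ are also in $D'$. For
small $\gamma$ it has bias $2\lambda$. On a $D''$-line, the difference
between the two sides of any identity for $U'$ has all its coordinates in
$\cP_5$. So every $D''$-line through a violating point contains another
one. By \eqref{eq:mix}, a non-empty set of violating points has density at
least $1/q-2\lambda$. For small $\gamma$ we conclude that $U'$ satisfies
all the identities exactly. Either $U'=0$ or Proposition~\ref{prop:exact}
applies to it. In both cases the second claim follows once $\delta\le1/q$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:provers}}\label{sec:provers}
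Write $a^g=P^g(0)\in\Sigma^N$. Events that mention an answer include the
condition that the prover does not abort. Each strategy commutes with
permutations of the positions. We first show that a non-zero answer is
non-zero in almost every position.

\begin{prop}\label{prop:nonzero}
Fix $\eta'>0$. For all large enough $q$ and $N$, and for every $g$ and $j$,
we have $\Pr[P^g\ne0\text{ and }a^g_j=0]\le3\eta'$.
\end{prop}

\begin{proof}
Drop the index $g$, and put $\theta=6/\sqrt q$. Let $X$ be the set of
positions $l$ for which $P_l$ is not the zero function. Moving the base
point along the line, and shifting the parameters to match, preserves the
distribution. Thus $\Pr[j\in X,\ a_j=0]\le\theta$ by
Proposition~\ref{prop:code}. By symmetry,
$\Pr[j\notin X,\ |X|>(1-\eta')N]\le\eta'$.

Call a set of positions \emph{partial} if its size is between $1$ and
$(1-\eta')N$. It remains to bound the probability that $X$ is partial. Fix
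$s$ with $(1-\eta')^s\le\eta'$. Let $h(X)$ consist of the $s$ smallest
elements of $X$, or of all its elements if it has fewer. Let
$X_1,X_2\subseteq X$ be the supports of the prover's first two samples. Any
answer is determined by the next $16$ parameters and samples, and given the
line these are independent of the first two parameters. So, except with
probability $2s\theta$, we have $h(X_1)=h(X)=h(X_2)$.

Let $p_{i,c}(z)$ be the probability that $X_i$ is partial and $h(X_i)=c$,
given that sample $i$ is taken at $z$. Given its size, $X_1$ is a uniformly
random set. Hence
$\Ex p_{1,c}\le\max\{1/N,(1-\eta')^s\}\le\eta'$ for every $c$. By
\eqref{eq:mix}, the probability that $X_1$ and $X_2$ are partial with
$h(X_1)=h(X_2)$ is at most
$$\sum_c\Ex p_{1,c}\Ex p_{2,c}+\frac2q\sum_c\|p_{1,c}\|_2\|p_{2,c}\|_2
\le\eta'+\frac2q.$$
This holds for either choice of half. The total is at most
$2\eta'+(2s+1)\theta+2/q$.
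\end{proof}

Next we decode a single table from the answers. Let $z_A$ be the common
points. For $j\in B$, put
$$p_g(\omega,b\mid z)=\Pr[a^g_A=\omega,\ a^g_j=b\mid z_A,\ z^g_j=z].$$
This does not depend on $j$, and we suppress $z_A$ in the notation. Let
$U_{z_A,\omega}(z)$ be a value $b$ that maximizes $p_0(\omega,b\mid z)$.
Let $U$ be this table for $\omega=a^0_A$, or the zero table if prover $0$
aborts. The random table $U$ is independent of all the runs in Step~1.

\begin{prop}\label{prop:decode}
For $g\ge1$ and $j\in B$, we have
$\Pr[a^g_A=a^0_A\text{ and }a^g_j\ne U(z^g_j)]\le6/\sqrt N$.
\end{prop}

\begin{proof}
Put
$$p_\omega(z)=\sum_bp_0(\omega,b\mid z),\qquad
\bar p_\omega=\Ex_zp_\omega(z),\qquad
e_\omega(z)=\sum_{b\ne U_{z_A,\omega}(z)}p_g(\omega,b\mid z).$$
The probability in question is $\Ex\sum_\omega\bar p_\omega e_\omega(z)$.

Consider a different experiment, in which the inputs of provers $0$ and $g$
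agree on $A\cup\{j\}$ and are independent elsewhere. By symmetry, the
probability that $j$ is the unique position of $A\cup\{j\}$ in which their
answers differ is at most $2/N$. If $b\ne U_{z_A,\omega}(z)$, then
$p_0(\omega,b\mid z)\le p_\omega(z)/2$. Hence
$\Ex\sum_\omega p_\omega(z)e_\omega(z)\le4/N$.

Now fix $z_A$ and $\omega$. The function
$z^0_B\mapsto\Pr[a^0_A=\omega\mid z^0]$ has values in $[0,1]$ and mean
$\bar p_\omega$. Its $N/2$ first-order parts $p_\omega(z^0_j)-\bar p_\omega$
are orthogonal, so $\Ex_z(p_\omega(z)-\bar p_\omega)^2\le2\bar p_\omega/N$.
Since $\sum_\omega\bar p_\omega\le1$ and $\sum_\omega e_\omega(z)^2\le1$,
the Cauchy--Schwarz inequality gives
$$\Ex\sum_\omega|p_\omega(z)-\bar p_\omega|\,e_\omega(z)\le\sqrt{2/N}.$$
Adding the two bounds proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:provers}]
Suppose that $P$ is valid and non-zero, say $P^g\ne0$. Discard the events
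of Proposition~\ref{prop:nonzero} for position $1$ in all classes, and for
position $N$ in class $1$. Their total probability is at most $60\eta'$.
Then $a^g_1\ne0$. Validity gives $a^1_1\ne0$, and so $a^1_N\ne0$.

Fix $n_0$ positions of $B-\{N\}$. By Proposition~\ref{prop:decode}, except
with probability $6(18n_0+1)/\sqrt N$, the table $U$ agrees with the
answers of provers $1,\ldots,18$ in these positions, and $U(z^1_N)=a^1_N$.
So if $\rank M(P)\le r$, then $U$ passes $n_0$ runs of the test and is
non-zero of rank at most $r$ at $z^1_N$. The runs and this uniform point
are independent of each other and of $U$. By Lemma~\ref{lem:test}, the
probability that we want to bound is at most
$$60\eta'+\frac{2^{r+4}}q+(1-\gamma)^{n_0}+\frac{6(18n_0+1)}{\sqrt N}.$$
Choose $\eta'$, then $q$ (which fixes $\gamma$), then $n_0$, and finally
$N$.
\end{proof}

\section{Conclusions and Open Problems}
The central remaining question is whether Theorem~\ref{thm:part} holds for
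graphs. A graph edge can be shared by only two singletons, while our
instances let many singletons share a hyperedge. We do not see how to avoid
this, and even a substantial explicit value of $\eps_0$ would be of
interest.

For \HkC{} a wide gap remains between Theorem~\ref{thm:hcut} and the ratio
$k-1$ of \cite{ZhaoNI05}. Is it NP-hard to achieve the ratio $k^{1-\eps}$?
Finally, our results do not address the versions with terminals, for which
the best possible ratio for symmetric functions is still unknown.

\appendix
\section{Omitted proofs from Section~\ref{sec:test}}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
We use the flat extension argument for moment matrices \cite{CurtoF96}.
Work with polynomials in the variables $X_i$ of the formula, modulo
$X_i^2=X_i$. Let $B_d$ be the space of those of degree at most $d$. Each
clause gives a polynomial $c\in B_3$ that vanishes exactly on its
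satisfying assignments. Let $\cM$ consist of the matrices
$(L(X_IX_{I'}))_{|I|,|I'|\le2r}$, where $L$ ranges over the linear
functionals on $B_{4r}$ that vanish on $cB_{4r-3}$ for every clause $c$.
The $\F$-span of $\cM$ has the same description over $\F$. Evaluation at a
satisfying assignment gives a matrix of rank $1$.

Conversely, suppose that $L\ne0$ is defined over $\F$ and gives rank at
most $r$. Let $W$ be a minimal set with $L(X_W)\ne0$. Take the rows
$I\subseteq W$ of size $\lfloor|W|/2\rfloor$ and the columns $W-I$. They
form a non-singular diagonal matrix of order at least $|W|$, so $|W|\le r$.
Hence the form $\langle f,g\rangle=L(fg)$ has rank at least $1$ on $B_r$
and at most $r$ on $B_{2r}$. For some $d$ with $r\le d<2r$, its ranks on
$B_d$ and $B_{d+1}$ are equal. Let $V\ne0$ be the quotient of $B_{d+1}$ by
the radical. Then $B_d$ maps onto $V$.

Define operators on $V$ by $T_i[f]=[X_if]$ for $f\in B_d$. They are well
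defined and self-adjoint, since $\langle X_if,g\rangle=\langle
f,X_ig\rangle$ for $f,g\in B_d$. For such $f$ and $g$ we also have
$\langle T_iT_j[f],[g]\rangle=L(X_iX_jfg)$. So the $T_i$ are commuting
idempotents. By induction on the degree, $f(T)[1]=[f]$ for $f\in B_{d+1}$.
In particular $[1]$ generates $V$ under these operators. For a clause $c$
we have $c(T)[1]=[c]=0$, because $d+1\le4r-3$, and thus $c(T)=0$. The
eigenvalues of a common eigenvector of the $T_i$ form a satisfying
assignment.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dirs}]
Choose $v_1,\ldots,v_c\in\F^m$ uniformly and independently. Let $S$ consist
of all $\theta\sigma^iv_j$ with $\theta\ne0$, $i\in[m]$ and $j\in[c]$. The
additive character indexed by $a\ne0$ has mean $\frac1c\sum_jY_j$ on $S$,
where
$$Y_j=\frac1m\sum_{i=1}^m\frac{q\,\mathbf 1[a\cdot\sigma^iv_j=0]-1}{q-1}.$$
Since $m$ is a power of two, $\sigma-1$ is nilpotent with a single Jordan
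block. Let $d$ be least with $(\sigma-1)^da=0$. At most $q^d$ vectors $a$
have a given value of $d$, and any $d$ cyclically consecutive shifts of $a$
are linearly independent. So $Y_j$ is an average of $m$ quantities, each of
which is the mean of $d$ independent centered variables in $[-1,1]$. By
convexity and Hoeffding's lemma, $\Ex\exp(tY_j)\le\exp(t^2/(2d))$ for all
real $t$. The probability that $S$ does not have bias $\lambda$ is
therefore at most
$$\sum_{d\ge1}2q^d\exp(-cd\lambda^2/2),$$
which is less than $1/2$ for a large constant $c$. For large $m$, the
probability that some $v_j$ is zero is also less than $1/2$. Exhaustive
search finds a suitable choice in time $2^{O_q(m)}$.
\end{proof}

\end{document}
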